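\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{The twisted $2k$-th moment of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann Hypothesis, we determine the order of magnitude of the
$2k$-th moment of $\zeta(s)$ twisted by an arbitrary Dirichlet polynomial of
length $T^\theta$, for every real $k>0$ and every $\theta<1$. The constants do
not depend on the coefficients, and the range of $\theta$ is best possible.
The untwisted upper bound is due to Radziwi\l\l{} for $k<2+\frac2{11}$ and to
Harper in general. For $k$ near $2$ we show that the untwisted moment agrees
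with the Keating--Snaith conjecture up to a factor $1+O(|k-2|)+o(1)$. Just to
the right of the half-line we treat all $k>-\frac12$. The main tool is a
pointwise bound for $\zeta(s)^k$ by short Dirichlet polynomials whose
quotients by $\zeta^k$ are bounded operators.
\end{abstract}

\maketitle

\section{Introduction.}

\noindent Keating and Snaith \cite{KS} predict that
\[
 M_k(T):=\int_T^{2T}|\zeta(\half+\ii t)|^{2k}\dd t\sim C_kT(\log T)^{k^2},
\]
where $C_k$ is an explicit smooth function of $k$. For $k=1$ this is a theorem
of Hardy and Littlewood, and for $k=2$, where $C_2=1/2\pi^2$, a theorem of
Ingham (see \cite[Ch.~7]{Tit}). The lower bound
$M_k(T)\gg_k T(\log T)^{k^2}$ holds for all $k>0$ \cite{RS,HS}.

On the Riemann Hypothesis the matching upper bound was long known only for
$k\le2$ \cite{HB}, a range in which it is now unconditional \cite{HRS}.
Soundararajan \cite{Sound} came within a factor $(\log T)^\varepsilon$ of it
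for every $k$. Radziwi\l\l{} \cite{Radz} proved it for $k<2+\frac2{11}$, and
Harper \cite{Harper} for all $k$, with a constant made explicit in \cite{Tao}.

Radziwi\l\l's argument passes through the twisted moments
\[
 M_k(T;A):=\int_T^{2T}|\zeta(\half+\ii t)|^{2k}|A(\half+\ii t)|^2\dd t,
 \qquad A(s)=\sum_{n\le T^\theta}\frac{a(n)}{n^s}.
\]
He remarks that it also bounds these sharply, for $\theta<1-k/2$ when $k<2$,
and for certain $\theta<1/11$ when $2<k<2+\frac2{11}$. Asymptotic formulae with
general coefficients were found for $k=1$ in \cite{BCH} ($\theta<1/2$) and
\cite{BCR} ($\theta<17/33$), and for $k=2$ in \cite{HY} ($\theta<1/11$) and
\cite{BBLR} ($\theta<1/4$). We obtain the order of magnitude in the full range
of both $k$ and $\theta$. Let $f_k$ be the multiplicative function below, and
put
\[
 Q_k(A):=\sum_{m,n}\frac{a(m)\overline{a(n)}}{[m,n]}
 f_k\Big(\frac{[m,n]}{(m,n)}\Big),\qquad
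 f_k(p^j):=\frac{\sum_{i\ge0}d_k(p^i)d_k(p^{i+j})p^{-i}}
 {\sum_{i\ge0}d_k(p^i)^2p^{-i}}.
\]

\begin{theorem}\label{T1}
Assume the Riemann Hypothesis. Let $k>0$ and $0<\theta<1$. For large $T$,
uniformly over all Dirichlet polynomials $A$ of length at most $T^\theta$,
\[
 M_k(T;A)\asymp_{k,\theta}T(\log T)^{k^2}Q_k(A).
\]
For every $k>0$ the upper bound is false when $\theta=1$.
\end{theorem}

The theorems of Radziwi\l\l{} and Harper are the upper bound for $A=1$. The
coefficients $a(n)$ are arbitrary complex numbers, so $A$ may mollify $\zeta$,
or may concentrate on the rare set where $\zeta$ is extremely large.

Balasubramanian, Conrey and Heath-Brown \cite{BCH} conjectured that their
formula for $M_1(T;A)$ persists for all $\theta<1$. Theorem \ref{T1} confirms
this up to a bounded factor.

\begin{corollary}\label{C1}
Under the assumptions of Theorem \ref{T1}, with $\gamma_0$ Euler's constant,
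\[
 M_1(T;A)\asymp_\theta T\sum_{m,n}\frac{a(m)\overline{a(n)}}{[m,n]}
 \Big(\log\frac{T(m,n)^2}{2\pi mn}+2\gamma_0+\log4-1\Big).
\]
\end{corollary}

\begin{corollary}\label{C2}
Under the assumptions of Theorem \ref{T1},
\[
 M_k(T;A)\le T\exp\Big((2k+o(1))\sqrt{\frac{\theta\log T}{\log\log T}}\Big)
 \sum_n\frac{|a(n)|^2}{n}.
\]
If $|a(n)|\le d_r(n)$ with $r>0$ fixed, then
$M_k(T;A)\ll T(\log T)^{(k+r)^2}$.
\end{corollary}

For $k\ge\half$ the constant $2k$ is optimal, by Soundararajan's resonator
\cite{Res} and H\"older's inequality. The second assertion extends
\cite[Lemma 4]{Radz}, where $k=2$ and $\theta<1/11$.

Our next result sharpens the untwisted bound. The constants of Conrey and Ghosh
\cite{CG} and Heath-Brown \cite{HB2} enclose $M_k(T)$ tightly near $k=0$ and
$k=1$, but the upper one is unbounded as $k\to2$. We obtain a tight enclosure
on both sides of $k=2$.

\begin{theorem}\label{T2}
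Assume the Riemann Hypothesis. Uniformly for $1\le k\le3$,
\[
 M_k(T)=\Big(\frac1{2\pi^2}+O\Big(|k-2|+\frac1{\log T}\Big)\Big)
 T(\log T)^{k^2}.
\]
\end{theorem}

Thus the Keating--Snaith formula holds if $k\to2$ as $T\to\infty$, however
slowly, and it is correct to within one percent on a fixed interval of $k$
around $2$. For comparison, the weighted central limit theorem of Fazzari
\cite{Faz} concerns the scale $|k-2|\asymp(\log\log T)^{-1/2}$.

Both theorems come from a statement that allows shifts, complex exponents and
short intervals.

\begin{theorem}\label{T3}
Assume the Riemann Hypothesis. Fix $0<\varepsilon<1$ and
$k_1,\dots,k_m\in\mathbb C$, and put $\kappa=\sum_j\max(0,-\Re k_j)$. Let
$|\Im\alpha_j|\le T/2$ and $0\le\Re\alpha_j\le1/\log T$, with
$\Re\alpha_j\ge\varepsilon/\log T$ whenever $\Re k_j<0$. Let $A$ have length at
most $N$, where $N\ge1$ and $NT^{2\kappa+\varepsilon}\le H\le T$, and write
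\[
 F(s)=A(s)\prod_{j\le m}\zeta(s+\alpha_j)^{k_j}=\sum_{n\ge1}\frac{b(n)}{n^s}.
\]
Then, uniformly for $\sigma=\half+\psi/\log T\in[\half,1]$,
\begin{equation}\label{order}
 \frac1H\int_T^{T+H}|F(\sigma+\ii t)|^2\dd t\asymp
 \sum_{n\le T}\frac{|b(n)|^2}{n^{2\sigma}}.
\end{equation}
If $\psi\ge2$, the left-hand side equals
$(1+O(e^{-\varepsilon\psi/4}))\sum_{n\ge1}|b(n)|^2n^{-2\sigma}$.
\end{theorem}

The last assertion extends \cite[Corollary 1]{Radz} to all $k>0$ and all
twists. For $A=1$, $H=T$ and $k_j>0$ the upper bound on the half-line is due to
Curran \cite{Curran}. Complex exponents were considered in \cite{Naj,Inoue}.
Theorem \ref{T3} also gives
\[
 \int_T^{2T}|\zeta(\sigma+\ii t)|^{2k}\dd t\asymp
 T\Big(\frac{\log T}{\psi}\Big)^{k^2}
 \qquad(-\half<k<0,\quad1\le\psi\le\half\log T),
\]
as conjectured by Gonek \cite{Gonek}. Bui and Florea \cite{BF} proved this for
shifts somewhat larger than $1/\log T$. This special case may overlap with the
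recent preprint \cite{BFH}, and we claim no priority for it.

To describe the method, for a formal Dirichlet series $F=\sum f(n)n^{-s}$ write
\[
 S(F;X):=\sum_{n\le X}\frac{|f(n)|^2}{n},
\]
and let $\|G\|_X$ be the least number such that
$S(GF;X)\le\|G\|_X^2S(F;X)$ for every $F$.

\begin{proposition}\label{P}
Assume the Riemann Hypothesis. Fix $k\in\mathbb C$ and $0<\varepsilon<1$, and
put $\kappa=\max(0,-\Re k)$. Let $\sigma=\half+\psi/\log T$ with
$0\le\psi\le3$, and with $\psi\ge\varepsilon$ if $\kappa>0$. There are finitely
many Dirichlet polynomials $E_\nu$, of length at most
$T^{2\kappa+\varepsilon}$, such that
\[
 |\zeta(\sigma+\ii t)^k|\le\max_\nu|E_\nu(\sigma+\ii t)|
 \quad(T/4\le t\le3T),\qquad
 \sum_\nu\|E_\nu\zeta^{-k}\|_T^2\ll1.
\]
\end{proposition}

Since $E_\nu A=(E_\nu\zeta^{-k})\cdot\zeta^kA$, the second inequality controls
the mean square of $E_\nu A$ without any knowledge of $A$.

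The plan of bounding a power of $\zeta$ pointwise by short polynomials is taken
from \cite{Radz}. Discarding the nearby zeros by their sign is Soundararajan's
idea \cite{Sound}. The division of the primes into ranges, with truncated
exponentials and a stopping rule, is Harper's \cite{Harper}. What we add is to
carry out these steps in the algebra normed by $\|\cdot\|_T$, where no moment
has to be computed. Such norms were used by Hilberdink \cite{Hil} to produce
large values of $\zeta$.

We do not obtain an asymptotic formula for $M_k(T)$ at any new fixed $k$. A
proof of the Riemann Hypothesis has recently been announced (see the
introduction of \cite{Pintz}). We have not examined it, and we keep the
hypothesis in our statements.

\textbf{Notation.} We write $s=\sigma+\ii t$ and
$\zeta^k=\exp(k\log\zeta)=\sum d_k(n)n^{-s}$, the logarithm being continued
horizontally from the right. Zeros of $\zeta$ are excluded from pointwise
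statements. Implied constants, the constant $C$, and the size required of $T$
may depend on $\varepsilon,\eta,\theta,K$, on the number of factors in Theorem
\ref{T3}, and on an upper bound for the moduli of the exponents. They never
depend on $A$. The \emph{mean value theorem} is the Montgomery--Vaughan estimate
$\int_I|\sum_{n\le X}c_nn^{-\ii t}|^2\dd t=(|I|+O(X))\sum|c_n|^2$ for intervals
$I$.

\section{Key ideas}

This section is unconditional. The number $\|G\|_X$ is the operator norm of
multiplication by $G$ on Dirichlet series taken modulo the terms with $n>X$.
Hence it is subadditive and submultiplicative, $\|1\|_X=1$, and
$\|e^G\|_X\le\exp\|G\|_X$. Truncating $F$ shows that it is non-decreasing in
$X$. Conjugating by the diagonal matrix $(n^{-\alpha})$ gives
\begin{equation}\label{shift}
 \|G(\cdot+\alpha)\|_T\le e\|G\|_T\qquad(0\le\Re\alpha\le1/\log T).
\end{equation}

\begin{lemma}\label{L1}
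Let $G=\sum g(n)n^{-s}$ be supported on prime powers. Then, with sums over
prime powers,
\[
 \|G\|_X\le\sum_{n\le X}\frac{|g(n)|}{\sqrt n},\qquad
 \|G\|_X^2\le\log X\sum_{n\le X}\frac{|g(n)|^2}{n\Lambda(n)}.
\]
If $|g(n)|\le\Lambda(n)/\log n$, then
$\|G\|_X\le(1+o(1))\sqrt{\log X/\log\log X}$.
\end{lemma}

\begin{proof}
The first bound follows from $\|n^{-s}\|_X\le n^{-1/2}$. Since
$\sum_{n\mid l}\Lambda(n)=\log l$, Cauchy's inequality gives
\[
 |(g*f)(l)|^2\le\log l\sum_{n\mid l}\frac{|g(n)|^2}{\Lambda(n)}|f(l/n)|^2.
\]
Dividing by $l$ and summing over $l\le X$ gives the second bound. For the last
claim, the terms $n\le\log X$ have norm $O(\sqrt{\log X}/\log\log X)$ by the
first bound. To the others apply the second bound and
$\sum_{n>y}\Lambda(n)/(n\log^2n)\sim1/\log y$.
\end{proof}

We now consider series
\begin{equation}\label{class}
 G(s)=\sum_{n\ge2}\frac{c(n)\Lambda(n)}{n^s\log n}
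 \quad\text{with}\quad
 \sum_{n\le x}\frac{|c(n)|^2\Lambda(n)}{n}\le K\log x\quad(x\ge2).
\end{equation}
Fix $0<\eta<\frac14$. Let $L_0$ be a sufficiently large constant, let $X$ be
large, and set
\[
 L_j=(1+\eta)^jL_0,\qquad x_j=X^{1/L_j}.
\]
Let $J$ be the last index with $x_J\ge16$, so that $x_J<32$. For $j<J$ let
$G_j$ be the part of $G$ with $x_{j+1}<n\le x_j$, and let $G_J$ be the part with
$n\le x_J$.

\begin{lemma}\label{L2}
For $0\le j\le J$ we have $\|G_j\|_X\ll\sqrt{L_j}$, and there is a Dirichlet
polynomial $R_j$, with constant term $1$ and length at most $X^\eta$, such that
\[
 \|R_je^{-G}\|_X+\|R_j^{-1}e^G\|_X\le\exp(C\sqrt{L_j}).
\]
At any point $s$ where $|G_i(s)|\le L_i^{1-\eta}$ for all $j\le i\le J$, we have
\[
 \Big|\exp\sum_{j\le i\le J}G_i(s)\Big|\le2|R_j(s)|.
\]
\end{lemma}

\begin{proof}
Partial summation in \eqref{class} gives
\[
 \sum_{n\ge x}\frac{|c(n)|^2\Lambda(n)}{n\log^2n}\ll\frac K{\log x}
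 \qquad(x\ge2).
\]
By Lemma \ref{L1}, both $G_j$ and the part $G_j^+$ of $G$ with $n>x_j$ have norm
$O(\sqrt{KL_j})$, with an absolute constant.

Let $e_m(z)=\sum_{l\le m}z^l/l!$. In any Banach algebra, $\|z\|\le m/10$ implies
\begin{equation}\label{taylor}
 \|e_m(z)e^{-z}-1\|\le e^{m/10}\sum_{l>m}(e/10)^l\le e^{-m}.
\end{equation}
Put $m_i=\lceil10L_i^{1-\eta}\rceil$ and
$R_j=\prod_{j\le i\le J}e_{m_i}(G_i)$. If $L_0$ is large, then
\[
 \|G_i\|_X\le m_i/10,\qquad\sum_im_i/L_i\le\eta,\qquad\sum_ie^{-m_i}\le1/10.
\]
The second inequality bounds the length of $R_j$. By the other two and
\eqref{taylor}, the product $\Pi=\prod_{i\ge j}e_{m_i}(G_i)e^{-G_i}$ satisfies
$\|\Pi-1\|_X\le\half$. So $\Pi$ and $\Pi^{-1}$ have norm at most $2$. The norm
bounds follow because $R_je^{-G}=\Pi\exp(-G_j^+)$. Using \eqref{taylor} in
$\mathbb C$ instead, we get $|\Pi(s)|\ge\half$ at the points in the last claim.
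\end{proof}

A first consequence is that no choice of $A$ can move most of the mass of
$e^GA$ far beyond the length of $A$.

\begin{lemma}\label{L3}
Let $G$ satisfy \eqref{class}, let $A$ have length at most $N$ with
$1\le N\le T$, and let $0<\eta<\frac14$. Put $F=e^GA$ and $Y=NT^\eta$. Then
\[
 S(F;Y^u)\ll u^CS(F;Y)\qquad(u\ge1).
\]
\end{lemma}

\begin{proof}
Let $Z\ge Y$. As $Y\le T^2$, we have $N\le Y^{1-\eta/2}\le Z^{1-\eta/2}$. Apply
Lemma \ref{L2} with $X=Z^2$ and with $\eta/4$ in place of $\eta$. Then $R_0A$
has length at most $Z$, and the two norm bounds give
\[
 S(F;Z^2)\ll S(R_0A;Z^2)=S(R_0A;Z)\ll S(F;Z).
\]
Now iterate, with $Z=Y,Y^2,Y^4,\dots$.
\end{proof}

\section{The work of Selberg.}

Assume the Riemann Hypothesis, and write $\rho=\half+\ii\gamma$ for the
non-trivial zeros. For $16\le x\le t$ put
\[
 \sigma_1=\half+\frac2{\log x},\qquad s_1=\sigma_1+\ii t,\qquad
 \Lambda^*(n)=\Lambda(n)\min\Big(1,\frac{2\log(x/n)}{\log x}\Big),
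\]
and $\mathcal E=\log t+|\sum_{n\le x}\Lambda^*(n)n^{-s_1}|$. Selberg proved (see
\cite[\S14.21]{Tit}, where our $x$ is called $x^2$) that for $u\ge\sigma_1$,
\begin{equation}\label{selberg}
 -\frac{\zeta'}{\zeta}(u+\ii t)=\sum_{n\le x}\frac{\Lambda^*(n)}{n^{u+\ii t}}
 +O(x^{1/4-u/2}\mathcal E),\qquad
 \sum_\rho\frac{\sigma_1-\half}{|s_1-\rho|^2}\ll\mathcal E.
\end{equation}

\begin{lemma}\label{L4}
Assume the Riemann Hypothesis. Let $0<\eta<\frac14$, $16\le x\le T^{1/3}$,
$L=\log T/\log x$ and $\sigma=\half+\psi/\log T$ with $0\le\psi\le3$. There are
Dirichlet polynomials $P_1,P_2,P_3$, of length at most $x$ and with
coefficients $O(\Lambda(n)/\log x)$, with the following property. If
$T/4\le t\le3T$ and $\max_i|P_i(s)|\le\eta L$, then
\[
 \log\zeta(s)=\sum_{2\le n\le x}\frac{\Lambda(n)}{n^s\log n}-\Delta+O(L),
\]
where $\Delta$ is real and non-negative. If also $\psi\ge\eta$, then
$\Delta\le(1+2\eta)L\log L+O(L)$.
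\end{lemma}

\begin{proof}
For $2\le n\le x$ let the $n$-th coefficients of $P_1,P_2,P_3$ be, respectively,
\[
 \frac{\Lambda^*(n)n^{\sigma-\sigma_1}}{\log x},\qquad
 \frac{2\Lambda(n)n^{\sigma-1/2}\log(x/n)}{\log^2x},\qquad
 \frac{\Lambda(n)-\Lambda^*(n)n^{\sigma-\sigma_1}}{\log n}.
\]
They have the stated size, since $1\le(\sigma_1-\sigma)\log x\le2$ and
$\Lambda^*(n)=\Lambda(n)$ for $n\le\sqrt x$.

The bound on $P_1$ gives $\mathcal E\ll\log T$, and hence
$(\zeta'/\zeta)(s_1)\ll\log T$. Integrating \eqref{selberg} over $u\ge\sigma_1$
and using the bound on $P_3$, we get
\[
 \log\zeta(s_1)=\sum_{2\le n\le x}\frac{\Lambda(n)}{n^s\log n}+O(L).
\]
Put $z_\rho=(\sigma_1-\sigma)/(s_1-\rho)$, so that
$1-z_\rho=(s-\rho)/(s_1-\rho)$. Both numbers have modulus at most $1$, and
$\sum|z_\rho|^2\ll L$ by \eqref{selberg}. For $\sigma\le u\le\sigma_1$ the
Hadamard product gives
\[
 \frac{\zeta'}{\zeta}(u+\ii t)=\frac{\zeta'}{\zeta}(s_1)
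 +\sum_\rho\Big(\frac1{u+\ii t-\rho}-\frac1{s_1-\rho}\Big)+O(1).
\]
Integrating over this range,
\[
 \log\zeta(s)=\log\zeta(s_1)+\sum_\rho\big(\log(1-z_\rho)+z_\rho\big)+O(L).
\]
If $|t-\gamma|\log x>\eta$, then $|1-z_\rho|\ge\eta/3$, and the summand is
$O(|z_\rho|^2)$. Otherwise $|z_\rho|\ge1/3$, and the summand is
$\log|1-z_\rho|+O(|z_\rho|^2)$. This proves the formula, with
\[
 \Delta=\sum_{|t-\gamma|\log x\le\eta}\log\frac{|s_1-\rho|}{|s-\rho|}\ge0.
\]

If $\psi\ge\eta$, each term here is at most $\log(3L/\eta)$. We count the terms
with the Fej\'er kernel, as in \cite{GG}. The Guinand--Weil explicit formula
\cite[Lemma 1]{GG} gives
\[
 \sum_\gamma\Big(\frac{\sin(\frac12(t-\gamma)\log x)}
 {\frac12(t-\gamma)\log x}\Big)^2=L-\Re P_2(s)+O(1)\le(1+\eta)L+O(1).
\]
Each zero occurring in $\Delta$ contributes at least $1-\eta^2/12$ to the left.
So there are at most $(1+2\eta)L+O(1)$ of them.
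\end{proof}

\section{Proof of Proposition \ref{P}.}

Put $\lambda=2\kappa+\varepsilon/2$, and choose $0<\eta<\varepsilon/4$ so small
that
\begin{equation}\label{eta}
 (1+\eta)(1+2\eta)\kappa-(\half-\eta)\lambda\le-\varepsilon/8.
\end{equation}
Apply Lemma \ref{L2} with $G=k\log\zeta$ and $X=T$, taking $L_0\ge3$ so large
that also $L_0^{-\eta}\le\eta$. For $0\le j\le J$ let $\mathcal F_j$ consist of
$G_j$ and the three polynomials of Lemma \ref{L4} with $x=x_j$. Every
$P\in\mathcal F_j$ has length at most $x_j$, and $\|P\|_T\ll\sqrt{L_j}$ by
Lemmas \ref{L1} and \ref{L2}.

Given $t$, call $j$ \emph{good} if $|P(s)|\le L_j^{1-\eta}$ for all
$P\in\mathcal F_j$. The index $J$ is good, because $x_J<32$ and $L_J\gg\log T$.
Let $j$ be the least index such that $j,j+1,\dots,J$ are all good. Since
$-\Re(k\Delta)\le\kappa\Delta$, Lemmas \ref{L4} and \ref{L2} give
\[
 |\zeta(s)^k|\le U_j|R_j(s)|,\qquad
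 U_j:=\exp\big((1+2\eta)\kappa L_j\log L_j+CL_j\big).
\]
If $j\ge1$, then some $P\in\mathcal F_{j-1}$ has $|P(s)|>L_{j-1}^{1-\eta}$. The
pointwise bound therefore holds for the family consisting of $E_0=U_0R_0$ and
\[
 E_{j,P}=U_jR_j\cdot\big(P/L_{j-1}^{1-\eta}\big)^{\lfloor\lambda L_{j-1}\rfloor}
 \qquad(1\le j\le J,\ P\in\mathcal F_{j-1}).
\]
These have length at most $T^{\eta+\lambda}\le T^{2\kappa+\varepsilon}$.

By Lemma \ref{L2}, $\|E_0\zeta^{-k}\|_T\ll1$. By the same lemma,
submultiplicativity and \eqref{eta},
\begin{align*}
 \|E_{j,P}\zeta^{-k}\|_T
 &\le U_je^{C\sqrt{L_j}}
 \big(CL_{j-1}^{\eta-1/2}\big)^{\lfloor\lambda L_{j-1}\rfloor}\\
 &\le\exp\Big(-\frac\varepsilon8L_{j-1}\log L_{j-1}+O(L_{j-1})\Big).
\end{align*}
There are at most four polynomials $P$ for each $j$, and $L_j$ grows
geometrically. So the squares of these norms have a bounded sum. \qed

\section{Proof of Theorem \ref{T3}}

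Put $\eta=\varepsilon/4$, $Y=NT^\eta$ and
$B_\sigma(Z)=\sum_{n\le Z}|b(n)|^2n^{-2\sigma}$. Lemma \ref{L3}, applied to
$F(\cdot+\sigma-\half)$, gives
\begin{equation}\label{double}
 B_\sigma(Y^u)\ll u^CB_\sigma(Y)\quad(u\ge1),\qquad\text{so that}\qquad
 B_\sigma(T)\asymp B_\sigma(Y).
\end{equation}

\emph{The upper bound for $\psi\le2$.} Apply Proposition \ref{P} to each factor
$\zeta(s+\alpha_j)^{k_j}$, with $\varepsilon/m$ in place of $\varepsilon$, and
call the resulting polynomials $E^{(j)}_\nu$. For $t$ in
$I=[T-T^\eta,T+H+T^\eta]$ we get $|F(s)|^2\le\sum_D|D(s)|^2$, where $D$ runs over
the products
\[
 D(s)=A(s)\prod_jE^{(j)}_{\nu_j}(s+\alpha_j)
 =F(s)\prod_j\big(E^{(j)}_{\nu_j}\zeta^{-k_j}\big)(s+\alpha_j).
\]
Each $D$ has length at most $NT^{2\kappa+\varepsilon}\le H$. By the mean value
theorem, \eqref{shift} and the norm bound in Proposition \ref{P},
\begin{equation}\label{upper}
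 \int_I|F(\sigma+\ii t)|^2\dd t\ll H\sum_DS(D;T)\ll HS(F;T)\ll HB_\sigma(Y).
\end{equation}

\emph{Passing between lines.} We use a smoothed form of \cite[Lemma 2]{Radz}.
Fix a smooth $V\colon\mathbb R\to[0,1]$ with $V(u)=1$ for $u\le-\eta$ and
$V(u)=0$ for $u\ge0$. The entire function
$\widetilde V(z)=-\int V'(u)e^{uz}\dd u$ satisfies $\widetilde V(0)=1$ and
$\widetilde V(z)\ll_l\max(1,e^{-\eta\Re z})(1+|z|)^{-l}$ for every $l$. For
$1\le Z\le T$,
\[
 D_Z(s):=\sum_n\frac{b(n)}{n^s}V\Big(\frac{\log(n/Z)}{\log T}\Big)
 =\frac1{2\pi\ii}\int_{(2)}F(s+w)Z^w\widetilde V(w\log T)\frac{\dd w}w.
\]
Let $\half\le\sigma'\le\sigma-1/\log T$ and $T\le t\le T+H$. Truncate the
integral at $|\Im w|=T^\eta$ and move it to $\Re w=\sigma'-\sigma$, using
dominated convergence if $\sigma'=\half$.

In this region $F\ll T^C\max|a(n)|$. Indeed $\zeta\ll T$ and
$\arg\zeta\ll\log T$, while $1/\zeta\ll T^C$ at distance at least
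$\varepsilon/\log T$ from the half-line \cite[Theorem 13.23]{MV}. Also
$\max|a(n)|\ll T^CB_\sigma(Y)^{1/2}$, because
$A=F\prod_j\zeta(\cdot+\alpha_j)^{-k_j}$. Taking $l$ large to dispose of the
tails and the horizontal segments, we obtain
\begin{equation}\label{mellin}
 |F(s)-D_Z(s)|\ll\Big(\frac{T^\eta}Z\Big)^{\sigma-\sigma'}
 \int_{|v|\le T^\eta}|F(\sigma'+\ii t+\ii v)|\,\omega(v)\dd v
 +\frac{B_\sigma(Y)^{1/2}}T,
\end{equation}
where $\omega(v)=(1+|v|\log T)^{-2}\log T$ has integral $2$.

\emph{The asymptotic formula.} Let $\psi\ge2$, and take
$\sigma'=\half+1/\log T$ and $Z=YT^{2\eta}$. Note that
$B_{\sigma'}(Y)\le Y^{2(\sigma-\sigma')}B_\sigma(Y)$. Hence \eqref{mellin},
Cauchy's inequality and \eqref{upper} give
\begin{equation}\label{approx}
 \int_T^{T+H}|F(s)-D_Z(s)|^2\dd t\ll e^{-2\eta\psi}HB_\sigma(Y).
\end{equation}
By \eqref{double} and $Y\ge T^\eta$,
\[
 B_{\sigma'}(\infty)\le\sum_{u\ge1}e^{-2\eta(u-1)}B_{1/2}(Y^u)
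 \ll B_{\sigma'}(Y).
\]
Consequently
\[
 \sum_{n>YT^\eta}\frac{|b(n)|^2}{n^{2\sigma}}
 \le(YT^\eta)^{-2(\sigma-\sigma')}B_{\sigma'}(\infty)
 \ll e^{-2\eta\psi}B_\sigma(Y),
\]
and in particular $B_\sigma(\infty)\asymp B_\sigma(Y)$. The coefficients of $D_Z$
equal $b(n)$ for $n\le YT^\eta$, and $Z/H\le T^{-\eta}\le e^{-2\eta\psi}$. So the
mean square of $D_Z$ on $[T,T+H]$ is $(1+O(e^{-2\eta\psi}))B_\sigma(\infty)$.
With \eqref{approx} and the triangle inequality this proves the asymptotic
formula. The same argument applies on $I'=[T+T^\eta,T+H-T^\eta]$.

\emph{The lower bound.} We now have the upper bound in \eqref{order} for all
$\psi$. We also have the lower bound, even on $I'$, when $\psi$ is at least some
constant $\psi_0$. Let $\psi<\psi_0$ and $\sigma_0=\half+(\psi_0+1)/\log T$. Use
\eqref{mellin} with $(\sigma_0,\sigma)$ in place of $(\sigma,\sigma')$, and with
$Z=1$, so that $D_Z=0$. This gives
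\[
 HB_{\sigma_0}(Y)\ll\int_{I'}|F(\sigma_0+\ii t)|^2\dd t
 \ll\int_T^{T+H}|F(\sigma+\ii t)|^2\dd t+\frac{HB_{\sigma_0}(Y)}{T^2}.
\]
Since $B_{\sigma_0}(Y)\asymp B_\sigma(Y)$, the proof is complete. \qed

\section{Proof of Theorem \ref{T1} (and Corollaries \ref{C1} and \ref{C2})}

Let $\zeta_T(s)=\prod_{p\le T}(1-p^{-s})^{-1}$ and $F=\zeta_T^kA$, where $A$ has
length at most $N\le T$. Expanding the square and using multiplicativity,
\begin{equation}\label{euler}
 S(F;\infty)=Q_k(A)\prod_{p\le T}\sum_{i\ge0}\frac{d_k(p^i)^2}{p^i}
 \asymp(\log T)^{k^2}Q_k(A).
\end{equation}
The series $k\log\zeta_T(s-1/\log T)$ satisfies \eqref{class} with $K\ll1$,
since $c(p)\le ek$ and the higher prime powers contribute $O(1)$. So Lemma
\ref{L3} applies to $F^*=F(\cdot-1/\log T)$. For fixed $0<\eta<\frac14$ and
$Y=NT^\eta$ it gives
\begin{equation}\label{tail}
 S(F;\infty)\le\sum_{u\ge1}e^{-2\eta(u-1)}S(F^*;Y^u)\ll S(F^*;Y)\ll S(F;Y).
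\end{equation}
If $N=T^\theta$ with $\theta<1$, we may arrange that $Y\le T$. Then
\[
 S(F;\infty)\asymp S(F;T)=S(\zeta^kA;T),
\]
and the last quantity is $\asymp M_k(T;A)/T$ by Theorem \ref{T3}. With
\eqref{euler} this proves the first assertion of Theorem \ref{T1}.

For any $N\le T$, \eqref{euler}, \eqref{tail} and Lemma \ref{L1} give
\begin{equation}\label{gcd}
 (\log T)^{k^2}Q_k(A)\le
 \exp\Big((2k+o(1))\sqrt{\frac{\log Y}{\log\log Y}}\Big)
 \sum_n\frac{|a(n)|^2}n.
\end{equation}
Suppose that the upper bound in Theorem \ref{T1} held with $\theta=1$ for all
large $T$. Take $a(n)=n^{1/2+\ii T}$ for $T/2<n\le T$, and $a(n)=0$ otherwise.
Then $|A(\half+\ii t)|\gg T$ for $T\le t\le T+1$, so \eqref{gcd} would give
\begin{equation}\label{false}
 \int_T^{T+1}|\zeta(\half+\ii t)|^{2k}\dd t
 \ll\exp\big(C\sqrt{\log T/\log\log T}\big).
\end{equation}
The function $h(s)=(s-1)\zeta(s)/(s(1+s-\ii T))$ is holomorphic and bounded for
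$\sigma\ge\half$, so $|h|^{2k}$ is at most its Poisson integral. Together with
the monotonicity of $|\xi(\sigma+\ii T)|$ in $\sigma$ \cite[Lemma 1]{Radz}, this
gives
\[
 |\zeta(\half+\ii T)|^{2k}\ll|\zeta(\half+\tfrac1{\log T}+\ii T)|^{2k}
 \ll\log T\int_{\mathbb R}\frac{|\zeta(\half+\ii t)|^{2k}}{1+(t-T)^2}\dd t.
\]
By \eqref{false} we would have
$\log|\zeta(\half+\ii T)|\le C\sqrt{\log T/\log\log T}$ for all large $T$. But
Bondarenko and Seip \cite{BS} proved that
\[
 \max_{\sqrt T\le t\le T}\log|\zeta(\half+\ii t)|
 \gg\sqrt{\frac{\log T\log\log\log T}{\log\log T}}.
\]
This contradiction completes the proof of Theorem \ref{T1}. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
We follow Soundararajan's diagonalization, recorded in \cite{Moll}. Let
$N=T^\theta$ and $y_l=\sum_{l\mid n}a(n)/n$. As $f_1=1$, we have
$Q_1(A)=\sum_l\varphi(l)|y_l|^2$. Next,
\[
 (m,n)\log\frac m{(m,n)}=\sum_{lq\mid m,\ l\mid n}\varphi(l)\Lambda(q)
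 -\sum_{l\mid(m,n)}\varphi(l)\sum_{p\mid l}\frac{\log p}{p-1}.
\]
Indeed, with $g=(m,n)$, the last double sum and
$\sum_{l\mid g}\varphi(l)\log(g/l)$ both equal $g\sum_{q\mid g}\Lambda(q)/q$.
Therefore
\[
 \sum_{m,n}\frac{a(m)\overline{a(n)}}{[m,n]}\log\frac{mn}{(m,n)^2}
 =2\Re\sum_{lq\le N}\varphi(l)\Lambda(q)y_{lq}\overline{y_l}
 +O(Q_1(A)\log\log T).
\]
Since
$2\varphi(l)|y_{lq}y_l|\le\varphi(lq)|y_{lq}|^2+\varphi(l)|y_l|^2/\varphi(q)$,
the first term on the right has modulus at most
\[
 \sum_l\varphi(l)|y_l|^2\big(\log l+\log(N/l)+O(1)\big)=(\log N+O(1))Q_1(A).
\]
So the sum in Corollary \ref{C1} lies between $(1-\theta-o(1))Q_1(A)\log T$ and
$(1+\theta+o(1))Q_1(A)\log T$, and Theorem \ref{T1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The first bound follows from Theorem \ref{T1} and \eqref{gcd}, because $\eta$
is arbitrary. The second follows from \eqref{order} and $|d_k*a|\le d_{k+r}$.
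\end{proof}

\section{Proof of Theorem \ref{T2}}

Write $k=2+r$. By Theorem \ref{T1} we may assume $|r|\le1/20$. Fix a smooth real
function $W$, supported in $[-\frac1{100},\frac1{100}]$, with $W(0)=1$. Put
\[
 A_r(s)=\sum_n\frac{d_r(n)}{n^s}W\Big(\frac{\log n}{\log T}\Big),\qquad
 \widehat W(v)=\frac1{2\pi}\int W(u)e^{(1+\ii v)u}\dd u.
\]
The function $\widehat W$ is entire and decays rapidly on horizontal lines. With
$z=z(v)=(1+\ii v)/\log T$ we have
\begin{equation}\label{fourier}
 W\Big(\frac{\log n}{\log T}\Big)=\int_{\mathbb R}\widehat W(v)n^{-z}\dd v,
 \qquad\int_{\mathbb R}\widehat W(v)\dd v=1.
\end{equation}
We shall also use the following consequence of Mertens' estimates:
\begin{equation}\label{mertens}
 \sum_{p\le T}\frac{|p^{-w}-1|}p+\sum_{p>T}\frac{|p^{-w}|}p
 \ll\log(2+|w|\log T)\qquad\Big(\Re w\ge\frac1{2\log T}\Big).
\end{equation}

\emph{Reduction to a twisted fourth moment.} Let $s=\half+\ii t$ with
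$T\le t\le2T$. Truncating and shifting a contour, as for \eqref{mellin}, we find
\[
 A_r(s)-\zeta(s)^r=\int_{|v|\le\sqrt T}\widehat W(v)
 \big(\zeta(s+z)^r-\zeta(s)^r\big)\dd v+O\Big(\frac{1+|\zeta(s)|^r}T\Big).
\]
For every complex $U$,
\[
 |e^{rU}-1|\ll|r|e^{|U|/10}\le|r|\sum_\mu|e^{\mu U}|,
 \qquad\mu\in\{\pm\tfrac15,\pm\tfrac\ii5\}.
\]
Taking $U=\log\zeta(s+z)-\log\zeta(s)$ gives
\[
 |\zeta(s)|^2|\zeta(s+z)^r-\zeta(s)^r|
 \ll|r|\sum_\mu|\zeta(s)^{k-\mu}\zeta(s+z)^\mu|.
\]
Theorem \ref{T3} applies to each product on the right, with $\kappa\le1/5$. Its
coefficients are multiplicative, with $b(p)=k+\mu(p^{-z}-1)$. By
\eqref{mertens} its mean square on $[T,2T]$ is
\[
 \ll\exp\Big(\sum_{p\le T}\frac{|b(p)|^2}p\Big)\ll(2+|v|)^C(\log T)^{k^2}.
\]
By Minkowski's inequality, the norm of $\zeta^2A_r-\zeta^k$ in $L^2[T,2T]$ is
therefore $\ll(|r|+T^{-1/2})T^{1/2}(\log T)^{k^2/2}$. Since
$M_k(T)\ll T(\log T)^{k^2}$, it follows that
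\begin{equation}\label{reduce}
 M_k(T)=M_2(T;A_r)+O\big((|r|+T^{-1/2})T(\log T)^{k^2}\big).
\end{equation}

\emph{The formula of Hughes and Young.} Let $T_1=T^{49/50}$. Choose a smooth $g$
with $0\le g\le1$, equal to $1$ on $[T,2T]$, supported in $[T-T_1,2T+T_1]$, and
with $g^{(j)}\ll_jT_1^{-j}$. We have $|A_r(\half+\ii t)|^2\ll T^{1/100}$. By the
Lindel\"of bound, replacing the sharp cutoff in $M_2(T;A_r)$ by $g$ costs
$O(T^{1-1/200})$.

For coprime $h,l\le T^{1/100}$ and shifts $\alpha,\beta,\gamma,\delta\ll1/\log T$,
the main theorem of \cite{HY} states that
\begin{multline*}
 \int g(t)\Big(\frac hl\Big)^{-\ii t}\zeta(\half+\alpha+\ii t)
 \zeta(\half+\beta+\ii t)\zeta(\half+\gamma-\ii t)
 \zeta(\half+\delta-\ii t)\dd t\\
 =\sum_{\mathbf u}\frac{\mathcal A_{\mathbf u}\mathcal B_{\mathbf u}(h,l)}
 {\sqrt{hl}}\int g(t)\Big(\frac t{2\pi}\Big)^{e(\mathbf u)}\dd t
 +O\big(T^{3/4+\varepsilon}(hl)^{7/8}(T/T_1)^{9/4}\big).
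\end{multline*}
Here $\mathbf u=(u_1,u_2,u_3,u_4)$ runs over
\begin{gather*}
 (\alpha,\beta,\gamma,\delta),\quad(-\gamma,-\delta,-\alpha,-\beta),\quad
 (-\gamma,\beta,-\alpha,\delta),\\
 (-\delta,\beta,\gamma,-\alpha),\quad(\alpha,-\gamma,-\beta,\delta),\quad
 (\alpha,-\delta,\gamma,-\beta),
\end{gather*}
and
\[
 e(\mathbf u)=\frac{\sum_iu_i-\alpha-\beta-\gamma-\delta}2,\qquad
 \mathcal A_{\mathbf u}=\frac{\prod_{i\le2<j}\zeta(1+u_i+u_j)}
 {\zeta(2+\sum_iu_i)}.
\]
The function $\mathcal B_{\mathbf u}$ is multiplicative in the pair $(h,l)$.
With $\tau_{u,u'}(n)=\sum_{n_1n_2=n}n_1^{-u}n_2^{-u'}$ and $ab=0$, it is given by
\[
 \mathcal B_{\mathbf u}(p^a,p^b)=
 \frac{\sum_{j\ge0}\tau_{u_1,u_2}(p^{j+b})\tau_{u_3,u_4}(p^{j+a})p^{-j}}
 {\sum_{j\ge0}\tau_{u_1,u_2}(p^j)\tau_{u_3,u_4}(p^j)p^{-j}}.
\]

Average this formula over $\alpha,\beta,\gamma,\delta$ on the circles about $0$
of radii $j/(10\log T)$, for $j=1,2,3,4$ respectively. The left side is
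holomorphic, so its average is the unshifted integral. On these circles
$\mathcal A_{\mathbf u}\ll(\log T)^4$. Expanding $|A_r|^2$, the error terms total
$O(T^{9/10})$, and we get
\begin{equation}\label{main}
 M_2(T;A_r)=T\mathcal M(r)+O(T^{1-1/200}).
\end{equation}
Here $\mathcal M(r)$ is an average of linear combinations, with coefficients
$O((\log T)^4)$ independent of $r$, of the six sums
\[
 \Sigma_{\mathbf u}(r)=\sum_{m,n}\frac{d_r(m)d_r(n)}{[m,n]}
 W\Big(\frac{\log m}{\log T}\Big)W\Big(\frac{\log n}{\log T}\Big)
 \mathcal B_{\mathbf u}\Big(\frac m{(m,n)},\frac n{(m,n)}\Big).
\]

\emph{Dependence on $r$.} These sums are polynomials in $r$, and we bound them
for complex $|r|\le1$. Write $z_i=z(v_i)$. By \eqref{fourier},
$\Sigma_{\mathbf u}(r)$ is the integral against
$\widehat W(v_1)\widehat W(v_2)$ of the absolutely convergent product
\[
 \prod_p\Big(1+\frac{r(p^{-u_3}+p^{-u_4})}{p^{1+z_1}}
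 +\frac{r(p^{-u_1}+p^{-u_2})}{p^{1+z_2}}+\frac{r^2}{p^{1+z_1+z_2}}
 +O(p^{-3/2})\Big).
\]
By $|1+w|\le\exp(\Re w+|w|^2/2)$ and \eqref{mertens}, this product is
\[
 \ll(2+|v_1|+|v_2|)^C\,\big|(\log T)^{4r+r^2}\big|.
\]
Thus $\mathcal M(r)(\log T)^{-(2+r)^2}$ is holomorphic in $|r|\le1$ and bounded
there uniformly in $T$. By Schwarz's lemma it equals
$\mathcal M(0)(\log T)^{-4}+O(|r|)$. Finally $A_0=1$, so \eqref{main} and
Ingham's theorem give
$\mathcal M(0)=(\log T)^4/2\pi^2+O((\log T)^3)$. Inserting this in \eqref{main}
and \eqref{reduce} proves the theorem. \qed

\end{document}
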